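# Eigenvectors of sample covariance matrices are Haar in total variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $n\times N$ matrix with i.i.d. entries from a smooth symmetric law, and let $n/N\to c>0$. For $c$ below a threshold depending on the law, we prove that the entire eigenvector matrix of $XX^T$ is asymptotically Haar in total variation if and only if the fourth and sixth moments are Gaussian. In that case $XX^T$ itself is asymptotically Wishart in total variation. The threshold cannot be removed. At every aspect ratio we obtain the same conclusion for a positive proportion of the rows of the eigenvector matrix, jointly with all eigenvalues. The method also bounds the relative entropy between the full spectrum of a Wigner matrix and that of the GOE.

## 1. Introduction

Let $X$ be a real $n\times N$ matrix with i.i.d. entries $\xi\sim\mu$ of mean $0$ and variance $1$. Write $XX^T=U\operatorname{diag}(\lambda)U^T$, with the eigenvalues ordered and $U$ chosen uniformly among the possible eigenbases. For Gaussian entries, $U$ is Haar distributed and independent of $\lambda$.

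Silverstein [1] and Bai, Miao and Pan [2] asked whether $U$ is "asymptotically Haar" in general. Because the dimension grows, they studied a proxy: the partial sums of the squared coordinates of $U^Tx$ for one unit vector $x$. We answer the question in total variation.

### Previous results

* Silverstein [1] obtained a Brownian bridge limit for the proxy, for symmetric entries and $x=n^{-1/2}(\pm1,\dots,\pm1)$. Bai, Miao and Pan [2] treated analytic test functions. Convergence rates and mesoscopic central limit theorems are in [3, 4], and a Wigner analogue is in [5].
* Gaussian limits for finitely many eigenvector projections, or for $N^\delta$ of them with $\delta$ small, are proved in [6–9]. The largest family I know of is due to Benigni and Lopatto [10], who treat up to $N^{1/2-\varepsilon}$ projections for smooth generalized Wigner matrices. Gumbel laws for the largest entries are in [10, 11].
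* For log-concave entries, Bubeck and Ganguly [12] proved total variation universality of the off-diagonal part of $XX^T$ when $n\ll N^{1/3}$, up to logarithms.
* Chen and Li [13] proved that a matrix which polynomials of degree $C\log N$ cannot distinguish from the GOE has, after a fixed amount of Gaussian noise, a spectrum close to the GOE spectrum in total variation. Once its hypothesis is checked, this would give a qualitative form of the first assertion of Theorem C for laws with a Gaussian component. They show that the corresponding implication for eigenvectors is false.

### New results

Call $\mu$ **regular** if it has mean $0$, variance $1$ and a density $e^{-\psi}$, where $\psi$ is smooth, each derivative of $\psi$ grows at most polynomially, and $\liminf_{|x|\to\infty}\psi''(x)>0$. Such a law need not be log-concave or close to Gaussian. Let $P_t\mu$ be the law of $e^{-t}\xi+\sqrt{1-e^{-2t}}Z$, with $Z$ an independent standard Gaussian.

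Below, $\varepsilon>0$ is arbitrary, and $c_\varepsilon,C>0$ depend on $\mu$, $\varepsilon$ and any fixed bounds on $n/N$ or $k$.

**Theorem A.** *Let $\mu$ be regular and symmetric. There is $c_0(\mu)>0$ such that, if $n/N\to c\in(0,c_0)$, the following are equivalent:*

1. *$d_{TV}(U,\mathrm{Haar})\to0$;*
2. *$d_{TV}(XX^T,\mathrm{Wishart})\to0$;*
3. *$E\xi^4=3$ and $E\xi^6=15$.*

*Under (3), for $n\le c_\varepsilon N$ and every $T\ge0$, the law of $T^{1/2}XX^TT^{1/2}$ is within $CN^{-1/2+\varepsilon}$ of its Gaussian counterpart in total variation.*

**Theorem B.** *Let $\mu$ be regular and $n\asymp N$. Let $B$ be any deterministic $n\times k$ matrix with orthonormal columns. The total variation distance between $(\lambda,B^TU)$ and its Gaussian counterpart is at most*

* *$CN^{\varepsilon}\sqrt{k/N}$, if $\mu$ is symmetric, $E\xi^4=3$ and $k\le c_\varepsilon N$;*
* *$CN^{\varepsilon}\sqrt k/N$, if in addition $E\xi^6=15$;*
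* *$CN^{-1/4+\varepsilon}$, if $E\xi^3=0$, $E\xi^4=3$ and $k$ is fixed.*

In particular $U^Tx$ is asymptotically uniform on the sphere in total variation, for every unit vector $x$. The Brownian bridge limit sought in [1, 2] follows for these laws.

**Theorem C.** *Let $X$ be real symmetric of size $N$, with independent entries distributed as $\xi$ above the diagonal and as $\sqrt2\xi$ on it. Let $\lambda,U$ be its eigenvalues and eigenvectors.*

*If $\mu$ is regular with $E\xi^3=0$ and $E\xi^4=3$, then $d_{TV}(\lambda,\lambda^{GOE})\le CN^{-1/2+\varepsilon}$. For a unit vector $x$, the corresponding distance for $(\lambda,U^Tx)$ is at most $CN^\varepsilon\big(N^{-1/2}+(\sum_i|x_i|^5)^2\big)$.*

*If $\mu=P_t\mu_0$, with $t>0$ and $\mu_0$ regular with third moment zero, then $\mathrm{KL}(\lambda\,\|\,\lambda^{GOE})\le C$, whatever the fourth moment. Hence every spectral event of GOE probability $1-o(1)$ has probability $1-o(1)$.*

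The threshold in Theorem A must depend on the law.

**Proposition D.** *For every $c\in(0,1)$ and every $p$, there is a symmetric regular law whose first $p$ moments are Gaussian and for which $d_{TV}(U,\mathrm{Haar})\to1$ when $n/N\to c$.*

Total variation convergence is impossible for discrete entries. So these theorems do not replace the results above that need no density or no moment matching. I do not determine the optimal $c_0(\mu)$.

### The entropy bound

The upper bounds all follow from one estimate, for two models.

* **(C)** $\mathcal H=\mathbb R^{n\times N}$ with $n\asymp N$. The group $O(n)\times O(N)$ acts by $X\mapsto OXO'^T$.
* **(W)** $n=N$, and $\mathcal H$ is the space of symmetric matrices with inner product $\frac12\operatorname{tr}XX'$. The group $O(n)$ acts by $X\mapsto OXO^T$.

In both, $X=\sum_aX_ae_a$, where $(e_a)$ is the standard orthonormal basis of $\mathcal H$ and the $X_a$ are i.i.d. with law $\mu$. Let $\gamma$ be the standard Gaussian measure on $\mathcal H$.

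Let $V\subset\mathbb R^n$ be a subspace of dimension $k$, with orthogonal projection $Q=BB^T$. Let $G_V$ be the subgroup in which $O$ fixes $V$ pointwise. Take $R$ Haar distributed on $G_V$ and independent of $X$, and put
$$Y=RX,\qquad D(\mu,V)=\mathrm{KL}(\mathrm{Law}(Y)\,\|\,\gamma).$$
For an integer $r\ge4$ put
$$\beta=N^{2-r/2},\qquad q=\sum_{i,j}|Q_{ij}|^r\le k,\qquad q'=\begin{cases}0&\text{in (C)},\\ q&\text{in (W)}.\end{cases}$$

**Theorem E.** *Let $\mu$ be regular, with its first $r-1$ moments Gaussian. Assume one of the following:*

* *(a) the model is (C), $\mu$ is symmetric, $r\ge6$ and $k\le c_\varepsilon N$;*
* *(b) the model is (C) or (W), $r\ge4$ and $k$ is bounded.*

*Then $D(\mu,V)\le CN^\varepsilon(q+\beta)(q'+\beta)$. Moreover, $D(P_t\mu,V)\le C_t(q+\beta)(q'+\beta)$ for each fixed $t>0$.*

**Method.** Regard $R$ as a hidden rotation to be inferred from $Y$. The entropy is small if two samples from the posterior law of $R$ have small overlap. Conversely, the overlap is small if revealing one more direction adds little entropy. Together these facts give a superlinear recursion for the entropy. A geometric estimate starts the recursion: each coordinate direction $e_a$ is nearly tangent to the orbit of $X$.

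The proof borrows Stein kernels [14, 15], the pinning idea [16], the reverse heat flow [17], and a spectral gap criterion of Helffer and Ledoux [18]. Replicas and the removal of one column are standard devices in spin glass theory.

## 2. Preliminaries

We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, $|\cdot|_r$ for the $\ell^r$ norm, and $\|\cdot\|$ for the operator norm. Throughout, $N$ is large. Put $\iota=0$ in case (a) and $\iota=1$ in case (b). We also write $P_t$ for the Ornstein–Uhlenbeck semigroup on functions, with generator $\mathcal L=\Delta-x\cdot\nabla$.

**A class of laws.** Fix $K\ge1$. Let $\mathcal K$ consist of the laws whose first $r-1$ moments are Gaussian and which have a smooth density $\rho$ with
$$K^{-1}e^{-\psi_0}\le\rho\le Ke^{-\psi_0}\quad\text{for some }\psi_0\text{ with }\psi_0''\ge1/K.$$
In case (a) we also require symmetry. The law in Theorem E lies in $\mathcal K$ for large $K$, because $\psi$ is a bounded perturbation of a uniformly convex function. The class is preserved by $P_t$, since $1/K$-strong log-concavity is. In Sections 2–4, constants depend only on $K$, $r$ and the bounds on $n/N$, unless indicated.

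By the Bakry–Émery and Holley–Stroock theorems [19], products of a law in $\mathcal K$ satisfy a dimension-free logarithmic Sobolev inequality. They therefore have Gaussian concentration, and
$$\|F-EF\|_{L^p}\le C_p\|\nabla F\|_{L^p}\qquad(p\ge2).\tag{1}$$

For $\mu\in\mathcal K$ and $2\le p\le r$, there is a function $\phi_p$ with $|\phi_p|\le C$ such that
$$E[g''(\xi)-\xi g'(\xi)]=E[\phi_p(\xi)g^{(p)}(\xi)].\tag{2}$$
Indeed, set $\phi_2(x)=1-\rho(x)^{-1}\int_x^\infty y\rho(y)dy$ and $\phi_{p+1}(x)=\rho(x)^{-1}\int_x^\infty\phi_p\rho$, and integrate by parts. Taking $g=x^p$ shows that $E\phi_p=0$ for $p<r$, so each integral can also be written as $-\int_{-\infty}^x$. Boundedness follows from $\int_x^\infty(1+|y|)\rho(y)dy\le C\rho(x)$, valid to the right of the minimum of $\psi_0$, and from its mirror image.

**States.** We need to vary both $V$ and the number of columns. A *state* is a pair $s=(N',V)$, with $N'=N$ in (W). Let $D(\mu,s)$ be the entropy defined above, for a matrix with $N'$ columns. The state has *level at most $j$* if $\dim V\le j$ and $N-j\le N'\le N$. Let $D_j(\mu)$ be the supremum of $D(\mu,s)$ over these states.

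All levels will be at most $c_1N$, for a small constant $c_1$. When working in a single state we write $N$ for $N'$, which only affects constants. By data processing, $D$ is at most $CN^2$, increases with $V$, and decreases under $P_t$.

"Invariant" means $G_V$-invariant. The function $u_s=\log(d\,\mathrm{Law}(Y)/d\gamma)$ is invariant and $Eu_s(X)=D(\mu,s)$. For invariant $\varphi\ge0$,
$$E[\varphi(X)e^{-u_s(X)}]=\int\varphi\,d\gamma.\tag{3}$$

In Sections 2–4, $\mu\in\mathcal K$ and $0<\tau\le1/2$.

**Lemma 1.** *Let $2\le p\le r$. Suppose that every smooth invariant $g$ with polynomially bounded derivatives satisfies*
$$|E\mathcal Lg(X)|^2\le\mathcal S\sum_{j=1}^pE|\nabla^jg(X)|^2.$$
*Then $D(P_\tau\mu,s)\le C\tau^{1-p}\mathcal S$.*

*Proof.* Let $\nu$ and $u$ be the law of $Y$ and its log-density for the entry law $P_\tau\mu$. Since $\nu$ is a Gaussian convolution, $u$ has polynomially bounded derivatives. Put $g=P_\tau u$. The relative Fisher information is
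$$I=\int|\nabla u|^2d\nu=-\int\mathcal Lu\,d\nu=-E\mathcal Lg(X).$$
Mehler's formula and Bessel's inequality for Hermite polynomials give $|\nabla^jg|^2\le C\tau^{1-j}P_\tau|\nabla u|^2$. By invariance, $EP_\tau|\nabla u|^2(X)=I$. Hence $I^2\le C\tau^{1-p}\mathcal SI$. The Gaussian logarithmic Sobolev inequality $D\le I/2$ finishes the proof. ∎

Given $Y$, sample $\tilde R$ from the conditional law of $R$, independently of $(X,R)$. Define the overlaps
$$\Omega=\sum_i|\tilde O^TOe_i|_r^r,\qquad\Omega'=\sum_j|\tilde O'^TO'e_j|_r^r,$$
with $\Omega'=\Omega$ in (W).

**Lemma 2.** $D(P_\tau\mu,s)\le C\tau^{1-r}\|\Omega\|_{L^2}\|\Omega'\|_{L^2}$.

*Proof.* Let $T=\sum_a\phi_r(X_a)(Re_a)^{\otimes r}$. By (2) and invariance, $E\mathcal Lg(X)=E\langle\nabla^rg(Y),T\rangle$. So Lemma 1 applies with $\mathcal S=E|E[T\mid Y]|^2=E\langle T,\tilde T\rangle$, where $\tilde T$ is built from $\tilde R$ and $\tilde R^{-1}Y$. Finally,
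$$|\langle T,\tilde T\rangle|\le C\sum_{a,b}|\langle Re_a,\tilde Re_b\rangle|^r\le C\Omega\Omega'.\qquad∎$$

**Lemma 3.** *Let $X_t$ have entry law $P_t\mu$, and let $u_t$ be the corresponding log-density in the state $s$. For $t\ge\tau$,*
$$\|u_t(X_t)-Eu_t(X_t)\|_{L^r}\le C\tau^{-1}\sqrt{1+D(\mu,s)}.$$

*Proof.* Let $(Y_t)$ be the Ornstein–Uhlenbeck process started from $Y$, and write $D=D(\mu,s)$. Given $Y_t=y$, the law of $Y_{t-h}$ has density $e^{u_{t-h}-u_t(y)}$ with respect to the Mehler kernel at $y$. The mean of the standardized Gaussian variable under this tilt is $\sqrt{e^{2h}-1}\,\nabla u_t(y)$. Its squared length is at most twice the relative entropy of the tilt. This gives the reverse local logarithmic Sobolev inequality [19]
$$h|\nabla u_t(Y_t)|^2\le E[u_{t-h}(Y_{t-h})\mid Y_t]-u_t(Y_t).$$
Put $a_p(t)=\|u_t(X_t)\|_{L^p}$. By (1) and invariance,
$$\|u_t(X_t)-Eu_t(X_t)\|_{L^p}\le C_p\sqrt{\big(a_{p/2}(t-h)+a_{p/2}(t)\big)/h}.$$
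Also $a_1(t)\le D+1$ for all $t$. By induction, $a_{2^i}(t)\le C_i(D+1/h)$ for $t\ge ih$. Take $p=2^i\ge r$ and $h=\tau/i$ in the last display. ∎

## 3. The initial estimate

**Proposition 4.** *Fix $\kappa\in(0,c_1]$. For $N\ge N_0(\kappa,\mu)$,*
$$D_{\kappa N}(P_\tau\mu)\le C\tau^{-3}\kappa^{3/2}N^2,$$
*where $C$ does not depend on $\kappa$.*

*Proof.* In (C), identify $X$ with $\begin{pmatrix}0&X\\X^T&0\end{pmatrix}$ and extend $Q$ by zero. In both models, the Lie algebra $\mathfrak g$ of $G_V$ then consists of the antisymmetric matrices that kill $V$ and, in (C), are block diagonal. It acts on $\mathcal H$ by the antisymmetric operators $A\cdot Z=[A,Z]$. For an orthonormal basis $(E_\alpha)$ of $\mathfrak g$,
$$|A\cdot Z|\le C|A||Z|,\qquad\sum_\alpha|E_\alpha\cdot Z|^2\le CN|Z|^2.\tag{4}$$
The second bound is a direct computation for the full orthogonal algebra, and it passes to subspaces.

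Put $H=X/\sqrt N$ and define $J:\mathfrak g\to\mathcal H$ by $JA=[A,H]$. Let
$$\Pi=\kappa(\kappa+JJ^*)^{-1},\qquad p_a=\Pi e_a,\qquad A_a=N^{-1/2}J^*(\kappa+JJ^*)^{-1}e_a.$$
Then $e_a=p_a+A_a\cdot X$ and $|A_a|^2\le1/(\kappa N)$. Moreover
$$|p_a|^2\le\Pi_{aa}=\min_{A\in\mathfrak g}\big(|e_a-JA|^2+\kappa|A|^2\big)\le1.\tag{5}$$

**Step 1: reduction to $\Pi_{aa}$.** For invariant $g$ we have $g(X+te_a)=g(c_a(t))$, where $c_a(t)$ is the image of $X+te_a$ under $e^{-tA_a}\in G_V$. The derivatives of this curve at $0$ are
$$c_a^{(j)}=(-A_a\cdot)^{j-1}\big((j-1)e_a+p_a\big),\qquad|c_a^{(j)}|\le C_\kappa N^{-(j-1)/2}.$$
The chain rule gives
$$\partial_a^4g=\nabla^4g[p_a^{\otimes4}]+6\nabla^3g[p_a,p_a,c_a^{(2)}]+3\nabla^2g[c_a^{(2)},c_a^{(2)}]+4\nabla^2g[p_a,c_a^{(3)}]+\nabla g[c_a^{(4)}].\tag{6}$$

Say that a family $(z_a)$ has *Bessel bound* $M$ if $\sum_a\langle z_a,Z\rangle^2\le M|Z|^2$ for all $Z$. Then $|\sum_az_a\otimes T_a|^2\le M\sum_a|T_a|^2$ for any tensors $T_a$. The families $(e_a)$ and $(p_a)$ have Bessel bound $1$. If $(z_a)$ has Bessel bound $M$, then by (4)
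$$\sum_a\langle A_a\cdot z_a,Z\rangle^2\le\frac1{\kappa N}\sum_{a,\alpha}\langle z_a,E_\alpha\cdot Z\rangle^2\le C_\kappa M|Z|^2.$$
So $(c_a^{(2)})$ has Bessel bound $C_\kappa$.

Multiply (6) by $\phi_4(X_a)$ and sum over $a$. The tensor paired with $\nabla^4g$ has squared norm at most $C\sum_a|p_a|^6$. The next three have squared norm at most $C_\kappa N$, by the Bessel bounds. So does the last, by the triangle inequality. Now (2) and Lemma 1 give
$$D(P_\tau\mu,s)\le C\tau^{-3}\Big(\sum_aE\Pi_{aa}^3+C_\kappa N\Big).\tag{7}$$

**Step 2: a trial element in (5).** Let $e_a=e_ie_j^T+e_je_i^T$ with $i\ne j$. In (C), let $i$ be the row index. Put $\alpha_l=1$ for odd $l$ and $\alpha_l=\sqrt{n/N}$ for even $l$. Define vectors by $v_0=e_i$, $w_0=e_j$, $v_{-1}=w_{-1}=0$ and
$$Hv_l=\alpha_{l+1}v_{l+1}+\alpha_lv_{l-1},\qquad Hw_l=\alpha_{l+2}w_{l+1}+\alpha_{l+1}w_{l-1}.$$
The diagonal entries of fixed powers of $H$ approach, in probability, the moments of the semicircle law or of the symmetrized Marchenko–Pastur laws (for the latter, see [2, Corollary 1]). The recurrences above are those of the orthonormal polynomials of these laws. Hence, for fixed $l,l'$, both $\langle v_l,v_{l'}\rangle$ and $\langle w_l,w_{l'}\rangle$ tend to $\delta_{ll'}$ in probability.

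The event $\mathcal N=\{\|H\|\le C\}$ has probability $1-o(1)$. We claim that for fixed $l\ge1$, uniformly in the state and in $i,j$,
$$E[(|Qv_l|^2+|Qw_l|^2)1_{\mathcal N}]\le C\kappa+o(1),\tag{8}$$
with $C$ independent of $l$.

To see this, note that $v_l$ lies in one block. Its component along $e_i$ tends to zero. Its component along the normalized constant vector of the block has second moment $O(1/N)$ on $\mathcal N$, by exchangeability in $i$. On the orthogonal complement of these two vectors, its second moment matrix commutes with all permutations fixing $i$, so it is scalar. The scalar is at most $C/N$ because the trace is at most $1+o(1)$. The same argument applies to $w_l$, and (8) follows.

Put $\omega_l=\alpha_{l+1}(v_lw_l^T-v_{l+1}w_{l-1}^T)$. Then $\omega_0=e_ie_j^T$, and the recurrences give
$$[H,v_lw_{l-1}^T]=\omega_{l-1}-\omega_l.$$
Let $m=\lceil\kappa^{-1/2}\rceil$ and $F=\sum_{l=1}^m(1-\frac{l-1}m)v_lw_{l-1}^T$. Summation by parts yields
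$$[F^T-F,H]=e_a-\frac1m\sum_{l=1}^m(\omega_l+\omega_l^T).$$
In (C), $F$ is block diagonal. So in both models $A=(I-Q)(F^T-F)(I-Q)$ belongs to $\mathfrak g$. With probability $1-o(1)$, the event $\mathcal N$ holds and the Gram matrices of $(v_l)_{l\le m+1}$ and $(w_l)_{l\le m}$ have norm at most $2$. Then (5) gives
$$\Pi_{aa}\le C\Big(\frac1m+\kappa m+\sum_{l=1}^m\big(|Qv_l|^2+|Qw_{l-1}|^2\big)\Big).$$
By (8), $E\Pi_{aa}\le C(\sqrt\kappa+Q_{jj})+o(1)$.

**Step 3: summation.** By (4), $\Pi_{aa}$ is a $C_\kappa N^{-1/2}$-Lipschitz function of $X$. So (1) gives $E\Pi_{aa}^3\le C(\kappa^{3/2}+Q_{jj}^3)+o(1)$. In (C), $Q_{jj}=0$. In (W) we may exchange $i$ and $j$, and
$$\sum_{i,j}\min(Q_{ii},Q_{jj})^3\le\sum_{i,j}Q_{ii}Q_{jj}\le\kappa^2N^2.$$
The diagonal basis vectors in (W) contribute at most $N$. Insert these bounds in (7). ∎

## 4. Entropy controls overlap

Call a measure $\pi$ on $\mathbb R^d$, $d\le CN$, *spread* if $\int e^{\langle\theta,w\rangle}d\pi\le e^{C|\theta|^2/N}$ for all $\theta$. Its mass is then at most $1$, and the property is preserved by rotations. The uniform measure on a centered sphere of radius at most $1$, in a subspace of dimension at least $cN$, is spread.

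**Lemma 5.** *For suitable constants, the function $h(w)=cN\big(|w|_r-CN^{1/r-1/2}\big)_+^2$ satisfies $\int e^hd\pi\le2$ for every spread $\pi$.*

*Proof.* There are at most $(2ed/j)^j$ vectors in $\{0,\pm1\}^d$ with support of size $j$. Apply the Chernoff bound to each of them. Outside a set of mass $e^{-t}$, for every $j$, the $j$th largest of the numbers $Nw_i^2$ is at most $C(\log(2ed/j)+t/j)$. Since $r>2$, summing gives $\sqrt N|w|_r\le C(N^{1/r}+\sqrt t)$. Integrate over $t$. ∎

We will use this through the inequalities
$$|w|_r^r\le CN^{1-r/2}+C(h(w)/N)^{r/2}\tag{9}$$
and, for random variables $h\ge0$ and $\ell$ and an event $\mathcal E$,
$$E[1_{\mathcal E}e^{h-\ell}]\le2\quad\Longrightarrow\quad\|h1_{\mathcal E}\|_{L^r}\le\|\ell_+1_{\mathcal E}\|_{L^r}+C.\tag{10}$$

The next lemma is what allows $k$ to be proportional to $N$. It is the only place where symmetry is used. In model (C), let $\sigma$ be the uniform probability measure on $S^{N-1}$. Let $\mu_V$ be the law of $B^Tx$ for $x\sim\mu^{\otimes n}$, and let $f_V$ be its density with respect to the standard Gaussian measure on $\mathbb R^k$.

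**Lemma 6.** *Let $\mu\in\mathcal K$ be symmetric, let $\delta>0$ be a small constant, and let $k\le c_1N$ with $c_1$ small in terms of $\delta$. There are an invariant set $\mathcal G\subset\mathcal H$ and an invariant function $\Psi$ such that*
$$P(X\notin\mathcal G)\le e^{-cN},\qquad\|\Psi(X)_+\|_{L^r}\le C\sqrt{1+D(\mu,s)},$$
*and such that, for every $y\in\mathcal G$, the following measure is spread:*
$$\pi_y(dw)=e^{-\Psi(y)}f_V(B^Tyw)\,1\{|B^Tyw|^2\le\delta N\}\,\sigma(dw).$$

*Proof.* The case $k=0$ is trivial. Put $S=B^Tyy^TB$ and $\mathcal G=\{\|S/N-I\|\le\delta\}$. The columns of $B^TX$ are independent, isotropic and subgaussian. The standard covariance estimate [20, Theorem 5.39] therefore gives the bound on $P(X\notin\mathcal G)$, and the same bound under $\gamma$.

Under $f_V(B^Tyw)\sigma(dw)$, the vector $z=B^Tyw$ has distribution
$$c_{k,N}(\det S)^{-1/2}e^{F_S(z)}\mu_V(dz),\qquad F_S(z)=\frac{|z|^2}2+\frac{N-k-2}2\log(1-z^TS^{-1}z).$$
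For $y\in\mathcal G$ and $|z|^2\le4\delta N$, differentiation gives $\|\nabla^2F_S\|\le C\delta$. Also $F_S(0)=0$ and $\nabla F_S(0)=0$. Let $\chi$ be a smooth radial cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$. Then $\tilde F_S(z)=\chi(z/\sqrt{\delta N})F_S(z)$ is even and satisfies $\|\nabla^2\tilde F_S\|\le C\delta$ everywhere.

*Concentration.* Consider the probability measure
$$e^{-W(x)}dx\ \propto\ \exp\big(\tilde F_S(B^Tx)+\langle\theta,x\rangle\big)\,\mu^{\otimes n}(dx).$$
Its one-coordinate conditional laws are bounded perturbations of uniformly log-concave laws. They have spectral gap at least some $c_K>0$, uniformly in $\theta$ and in small $\delta$. The off-diagonal part of $\nabla^2W$ has norm at most $C\delta$. Following [18], apply Bochner's identity and then the one-dimensional gaps:
$$E(\Delta g-\nabla W\cdot\nabla g)^2\ge\sum_iE\big[(\partial_i^2g)^2+W_{ii}(\partial_ig)^2\big]-C\delta E|\nabla g|^2\ge(c_K-C\delta)E|\nabla g|^2.$$
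For small $\delta$ the measure thus has spectral gap at least $c_K/2$, so its covariance is bounded uniformly in $\theta$.

Let $m_S$ be the probability measure proportional to $e^{\tilde F_S}\mu_V$. It is centered by symmetry, and we have just bounded the Hessian of its log-Laplace transform. Hence
$$\int e^{\langle\theta,z\rangle}dm_S\le e^{C|\theta|^2},\qquad\int zz^Tdm_S\le CI.\tag{11}$$

On $\mathcal G$ define $\Psi=\log\big(c_{k,N}(\det S)^{-1/2}\int e^{\tilde F_S}d\mu_V\big)$. The $z$-marginal of $\pi_y$ is then dominated by $m_S$. Write $w=y^TBS^{-1}z+w^\perp$. We have $\|y^TBS^{-1}\|\le2/\sqrt N$. Given $z$, the vector $w^\perp$ is uniform on a sphere of radius at most $1$ in $\ker(B^Ty)$. So (11) shows that $\pi_y$ is spread.

*The size of $\Psi$.* The derivative of $\Psi$ with respect to $S$, in the direction $\dot S$, is
$$-\frac12\operatorname{tr}S^{-1}\dot S+\frac{N-k-2}2\int\chi\Big(\frac z{\sqrt{\delta N}}\Big)\frac{z^TS^{-1}\dot SS^{-1}z}{1-z^TS^{-1}z}\,dm_S.$$
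By (11), its absolute value is at most $C\sqrt k\,|\dot S|/N$. The admissible matrices $S$ form a convex set, and $|S(y)-S(y')|\le C\sqrt N|y-y'|$ on $\mathcal G$. So $\Psi$ is $C$-Lipschitz on $\mathcal G$. Extend it by $\inf_{y'\in\mathcal G}(\Psi(y')+C|y-y'|)$, which is invariant and $C$-Lipschitz.

For small $c_1$, (11) gives $m_S(|z|^2\le\delta N)\ge1/2$. So on $\mathcal G$ we have $e^{\Psi(y)}\le2\int f_V(B^Tyw)\sigma(dw)$, and the right side has $\gamma$-mean $2$. The $\gamma$-median of $\Psi$ is therefore at most $\log8$, and Gaussian concentration gives $\int\Psi d\gamma\le C$. The Gaussian transport–entropy inequality gives $E\Psi(Y)\le C+C\sqrt{D(\mu,s)}$. Since $\Psi(Y)=\Psi(X)$, inequality (1) completes the proof. ∎

The *neighbors* of a state $(N',V)$ are the states $(N',V+\mathbb Re_i)$, $i\le n$, and, in (C), the states $(N'-1,V+\mathbb Rx)$, $x\in\mathbb R^n$.

**Proposition 7.** *Suppose that $D(\mu,\cdot)\le\bar D$ at a state $s$ and at all its neighbors. Put $\Xi=\sqrt{1+\bar D}+\iota k$.*

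*(i) Let $\Delta\ge0$, and suppose that $D(P_\tau\mu,s')\le D(P_\tau\mu,s)+\Delta$ for all neighbors $s'$. Then*
$$D(P_{2\tau}\mu,s)\le C\tau^{-2r}(q+\Theta)(q'+\Theta),\qquad\Theta=\beta+N\Big(\frac{\Delta+\Xi}N\Big)^{r/2}.$$

*(ii) In model (C), some neighbor $s'=(N'-1,V+\mathbb Rx^*)$ satisfies*
$$D(P_{2\tau}\mu,s')\ge D(P_{2\tau}\mu,s)-C\tau^{-1}\Xi.$$

*Proof.* In this proof the entries have law $P_t\mu$, with $t=\tau$ for (i) and $t=2\tau$ for (ii). All densities refer to that law.

**Rows.** Let $s'=(N,V+\mathbb Re_i)$ and $v=O(I-Q)e_i$. The law $\pi$ of $v$ is spread. For $\Phi\ge0$, the average of $\Phi(RX,v)$ over $R$ is a $G_{V+\mathbb Re_i}$-invariant function of $X$. When $X\sim\gamma$, the variables $Y$ and $v$ are independent. So (3) gives
$$E[\Phi(Y,v)e^{-\ell}]=E\int\Phi(Y,v)\,\pi(dv),\qquad\ell=u_{s'}(X)-u_s(X).$$
Given $Y$, the replica $\tilde R$ is independent of $(X,R)$. Hence Lemma 5 gives $Ee^{h(\tilde O^Tv)-\ell}\le2$.

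Under the hypothesis of (i), Lemma 3 gives $\|\ell_+\|_{L^r}\le\Delta+C\tau^{-1}\Xi$. Since $\tilde O^TOe_i=Qe_i+\tilde O^Tv$, inequalities (9) and (10) yield
$$\|\Omega\|_{L^2}\le C\tau^{-r/2}(q+\Theta).\tag{12}$$
With Lemma 2, applied to $P_\tau\mu$, this proves (i) in model (W).

**Columns: a change of measure.** In model (C), write $X=(X',x)$, where $x$ is the last column. Put
$$w=O'e_N,\qquad s_x=(N-1,V+\mathbb Rx),\qquad z=B^Tx=B^TYw,\qquad\varrho=|(I-Q)x|.$$
Let $e^{\ell_0}$ be the conditional density of $\varrho$ given $z$, divided by the density of the chi distribution with $d=n-k$ degrees of freedom. We claim that for $\Phi\ge0$,
$$E\big[\Phi(Y,w)e^{-u_{s_x}(X')-\ell_0}\big]=\iint\Phi(y,w)f_V(B^Tyw)\,\sigma(dw)\,\gamma(dy).\tag{13}$$

To prove this, let $\bar\Phi(X',x)$ be the average of $\Phi(RX,O'e_N)$ over $R$. For fixed $x$, it is invariant in $X'$ under the group of the state $s_x$. By (3), the factor $e^{-u_{s_x}}$ makes $X'$ Gaussian. After integrating out $X'$, we have a function of $x$ that is invariant under rotations of $V^\perp$, hence a function of $(z,\varrho)$. The factor $e^{-\ell_0}$ makes $\varrho$ chi distributed and independent of $z$. The left side of (13) therefore equals $\int\bar\Phi\,f_V(B^Tx)\,d\gamma$, which is the right side.

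Next we bound $\ell_0$. Write $x=e^{-t}x_0+\sqrt{1-e^{-2t}}Z$. Given $x_0$ and $QZ$, the variable $\varrho/\sqrt{1-e^{-2t}}$ is noncentral chi, hence a Poisson mixture of chi variables. Each chi density is at most $1$. So the conditional density of $\varrho$ given $z$ is at most $C\tau^{-1/2}$. For $\varrho\ge\sqrt d/2$, the chi density with $d$ degrees of freedom is at least $ce^{-C(\varrho-\sqrt d)^2}$. Since $E\varrho^2=d$, concentration shows that $\mathcal E_0=\{\varrho\ge\sqrt d/2\}$ has probability at least $1-e^{-cN}$, and that
$$\|(\ell_0)_+1_{\mathcal E_0}\|_{L^r}\le C\tau^{-1}.$$

**Columns: the reference measure.** In case (a), take $\pi_y$ from Lemma 6 and set
$$\ell_1=\Psi(Y),\qquad\mathcal E=\mathcal E_0\cap\{Y\in\mathcal G,\ |z|^2\le\delta N\}.$$
In case (b), take $\pi_y=\sigma$, $\ell_1=\log f_V(z)$ and $\mathcal E=\mathcal E_0$. Here the Gaussian component gives $\ell_1\le|z|^2/2+Ck\log(1/\tau)$.

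In both cases $P(\mathcal E^c)\le e^{-cN}$ and $\|(\ell_1)_+\|_{L^r}\le C\tau^{-1}\Xi$. Put
$$\ell=u_{s_x}(X')-u_s(X)+\ell_0+\ell_1.$$
By (13), for $\Phi\ge0$,
$$E[1_{\mathcal E}\Phi(Y,w)e^{-\ell}]\le E\int\Phi(Y,w)\,\pi_Y(dw),\tag{14}$$
where $\pi_y=0$ outside $\mathcal G$ in case (a). Apply Lemma 3 to $u_s$ and, conditionally on $x$, to $u_{s_x}$. On $\mathcal E$ we obtain
$$\ell\le D(P_t\mu,s_x)-D(P_t\mu,s)+\zeta,\qquad\zeta\ge0,\quad\|\zeta\|_{L^r}\le C\tau^{-1}\Xi.\tag{15}$$

For (i), (14) and Lemma 5 give $E[1_{\mathcal E}e^{h(\tilde O'^Tw)-\ell}]\le2$. Use (9), (10) and (15) on $\mathcal E$, and $|\tilde O'^Tw|_r\le1$ on its complement. The same argument applies to every column, so $\|\Omega'\|_{L^2}\le C\tau^{-r/2}\Theta$. Together with (12) and Lemma 2, this proves (i).

For (ii), (14) with $\Phi=1$ gives $P(\mathcal E,\ \ell<-2)\le e^{-2}$. So with positive probability $\mathcal E$ holds, $\ell\ge-2$ and $\zeta\le C\tau^{-1}\Xi$. By (15), the value of $x$ at any such outcome can serve as $x^*$. ∎

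## 5. Proof of Theorem E

Proposition 7 adds Gaussian noise at each use. We compensate with the reverse heat flow of [17]. From now on $\mu$ is the law in Theorem E, and constants may depend on it.

**Lemma 8.** *There is $K$ with the following property. For every integer $L\ge1$ there are $t_0>0$ and laws $\mu^t\in\mathcal K$, $0\le t\le t_0$, with $\mu^0=\mu$, such that for all states $s$ and all $0\le h\le t$,*
$$D(\mu^{t-h},s)\le D(P_h\mu^t,s)+C_LN^2t^L.\tag{16}$$

*Proof.* Let $\rho$ be the density of $\mu$, and let $\mathcal L^*\rho=\rho''+(x\rho)'$. Put
$$\rho_t^\circ=\sum_{j<4L}\frac{(-t\mathcal L^*)^j\rho}{j!}=\rho\Big(1+\sum_{1\le j<4L}t^ja_j\Big).$$
The functions $a_j$ and their derivatives grow at most polynomially. The signed density $\rho_t^\circ$ has Gaussian moments up to order $r-1$, because $\mathcal L$ preserves the polynomials of degree less than $r$. Also $\|(\partial_t+\mathcal L^*)\rho_t^\circ\|_{L^1}\le Ct^{4L-1}$. By Duhamel's formula, the forward flow for time $h$ takes $\rho_t^\circ$ to within $Ct^{4L}$ of $\rho_{t-h}^\circ$ in $L^1$.

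Cut off the $a_j$ smoothly and evenly at $|x|\asymp t^{-\alpha}$, with $\alpha>0$ small. Since $\rho$ has Gaussian tails, this changes $\rho_t^\circ$ in $L^1$, and changes each moment, by less than any power of $t$. Restore the moments of orders $0,\dots,r-1$ by adding a combination of fixed functions in $C_c^\infty$ that are dual to the monomials and have the same parities.

The resulting density $\rho_t$ satisfies $\rho_t/\rho\to1$ in $C^1(\mathbb R)$ as $t\to0$. For small $t$ it defines a law $\mu^t\in\mathcal K$ with bounded Fisher information, and $d_{TV}(P_h\mu^t,\mu^{t-h})\le Ct^{4L}$. Since fourth moments are bounded, $W_2(P_h\mu^t,\mu^{t-h})\le Ct^L$.

The HWI inequality [21, Corollary 20.13] gives
$$\mathrm{KL}(\nu_0\|\gamma)\le\mathrm{KL}(\nu_1\|\gamma)+W_2(\nu_0,\nu_1)\sqrt{I(\nu_0\|\gamma)},$$
where $I$ is the relative Fisher information. Both $W_2^2$ and $I$ are additive over products, and neither increases under averaging over $G_V$. This proves (16). ∎

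### The recursion

Let $m\ge1$ be an integer with $j+2m\le c_1N$, and let $3\tau\le t_0$. Put
$$\kappa=\frac{j+2m}N,\qquad d=\frac{D_{j+2m}(\mu^{3\tau})}{N^2},\qquad\eta=\frac1N+\sqrt d+\iota\kappa,\qquad\vartheta=N^{1-r/2}+\Big(\frac{dN}m+\eta\Big)^{r/2}.$$
We claim that
$$\frac{D_j(\mu^\tau)}{N^2}\le C\tau^{-2r}\Big[(\kappa+\vartheta)(\iota\kappa+\vartheta)+\frac{m\eta}N\Big]+C\tau^L.\tag{17}$$

Write $\mu'=\mu^{3\tau}$, $\bar D=dN^2$ and $\Delta=\bar D/m$. Start from any state of level at most $j$. As long as some neighbor increases $D(P_\tau\mu',\cdot)$ by more than $\Delta$, make one of two moves.

* If the neighbor is $(N',V+\mathbb Re_i)$, move to it.
* If the neighbor is $(N'-1,V+\mathbb Rx)$, move to $(N'-1,V+\mathbb Rx+\mathbb Rx^*)$, with $x^*$ from Proposition 7(ii).

Each move raises the level by at most $2$. By monotonicity in $V$, it raises $D(P_\tau\mu',\cdot)$ by more than $\Delta$, and it lowers $D(P_{2\tau}\mu',\cdot)$ by at most $C\tau^{-1}N\eta$.

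The entropies lie in $[0,\bar D]$ up to level $j+2m$, so the process stops after fewer than $m$ moves. Proposition 7(i) applies at the final state, with $q\le\kappa N$, $q'\le\iota\kappa N$ and $\Theta\le CN\vartheta$. Adding the losses along the path and applying (16) proves (17).

### The iteration

Choose an integer $b>60r$ with $2r/b\le\min(\varepsilon,2/r)$, and put $L=(r+2)b$. Then choose $\tau_0$ small, independently of $N$. Define
$$\tau_l=3^{-l}\tau_0,\qquad\kappa_l=\tau_l^b,\qquad j_l=\begin{cases}(\kappa_0+\kappa_l)N/2&\text{in case (a)},\\ \kappa_lN&\text{in case (b)}.\end{cases}$$
We prove that
$$D_{j_l}(\mu^{\tau_l})\le\kappa_l^{5/3}N^2\quad\text{whenever }\kappa_lN\ge8+\iota k.\tag{18}$$
In this induction the constants do not depend on $\tau_0$ or $l$.

*Base case.* Proposition 4, applied to $\mu^{4\tau_0}$, and (16) give
$$D_{3\kappa_0N}(\mu^{3\tau_0})\le C\tau_0^{-3}\kappa_0^{3/2}N^2.$$
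Apply (17) with $\tau=\tau_0$, $j=\kappa_0N$ and $m=\lfloor\kappa_0N\rfloor$. Here $\eta\le C\tau_0^{-3/2}\kappa_0^{3/4}$ and $\vartheta\le C\tau_0^{-6}\kappa_0$. So the right side of (17) is at most $C\tau_0^{-2r-12}\kappa_0^{7/4}$. Since $b/12>5r\ge2r+12$, this is at most $\kappa_0^{5/3}$ for small $\tau_0$.

*Inductive step.* Apply (17) with $\tau=\tau_{l+1}$, $j=j_{l+1}$ and $m=\lfloor\kappa_lN/8\rfloor$. Then $j+2m\le j_l$, so
$$\eta\le C\kappa_l^{5/6},\qquad dN/m\le C\kappa_l^{2/3}.$$
In case (a), $r\ge6$ gives $\vartheta\le C\kappa_l^2$. In case (b), $\kappa+\vartheta\le C\kappa_l$. In both cases the right side of (17) is at most $C\tau_l^{-2r}\kappa_l^{11/6}$. For small $\tau_0$ this is at most $\kappa_{l+1}^{5/3}$, which proves (18).

### Conclusion

Let $c_\varepsilon=\kappa_0/2$. Take the last $l$ allowed in (18) and put $t=\tau_l\asymp N^{-1/b}$. Then
$$D_{k+2}(\mu^t)\le CN^{1/3}.$$
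From here on, the error in (16) is $O(N^{-r})$, which is $O(\beta^2)$.

Apply Proposition 7(i) to $\mu^t$ at every state of level at most $k+1$, with $\tau=t/3$ and $\Delta=\bar D=CN^{1/3}$. We have $\Theta\le C(\beta+N^{1-r/3})$. This is $O(1/N)$ in case (a) and $O(1)$ in case (b). Hence
$$D_{k+1}(\mu^{t/3})\le CN^{2r/b}\le CN^{2/r}.\tag{19}$$
Apply the proposition once more, to $\mu^{t/3}$ with $\tau=t/9$ and $\Delta=\bar D=CN^{2/r}$. Now $\Theta\le C\beta$, so
$$D(\mu^{t/9},V)\le CN^{\varepsilon}(q+\beta)(q'+\beta).$$
By (16) and data processing, $D(\mu,s)\le D(\mu^{t'},s)+CN^{-r}$ for all $t'\le t$. This proves the first bound of Theorem E.

The same inequality and (19) give $D_{k+1}(\mu)\le CN^{2/r}$. Applying Proposition 7(i) to $\mu$ itself, with a fixed $\tau$, proves the second bound. ∎

## 6. Proofs of the remaining statements

**Theorems B and C.** The conditional law of $(\lambda,B^TU)$ given the matrix is constant on $G_V$-orbits. So this pair has the same law whether it is computed from $X$ or from $Y$. Its relative entropy with respect to the Gaussian case is at most $D(\mu,V)$. By Pinsker's inequality, the total variation distance is at most $\sqrt{D(\mu,V)/2}$.

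For Theorem B use case (a) with $r=6$ and $r=8$, and case (b) with $r=5$. For Theorem C use case (b) with $r=5$ and $r=4$. Its last assertion follows from the inequality $P(\mathcal A)\log(1/P_{GOE}(\mathcal A))\le\mathrm{KL}+\log2$. ∎

**Theorem A, (3)⇒(2)⇒(1).** Regard $X$ as the first $n$ rows of an $N\times N$ matrix, and let $V$ be spanned by the first $n$ coordinate vectors. Then $XX^T$ is an invariant function of the square matrix. Theorem E(a) with $r=8$ bounds its relative entropy by $CN^{-1+\varepsilon}$ for $n\le c_\varepsilon N$. This gives (2) and the stated rate. The assertion for general $T$, and (1), follow by data processing.

For the converse and for Proposition D we use eigenvalue rigidity [22, Theorem 3.3], in the following weak form. If $n/N\to c\in(0,1)$ and the entries have subexponential tails, there is a deterministic vector $\bar\lambda$, independent of $\mu$, such that
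$$P(|\lambda-\bar\lambda|\le N^{0.6})\to1.\tag{20}$$

**Theorem A, (1)⇒(3).** Let $M_{ij}=U_{ij}^2-1/n$. For Haar $U$ we have $\|M\|\le n^{-1/4}$ with probability tending to one.

To see this, replace $U_{ij}^2$ by $\min(U_{ij}^2,C\log n/n)$. With probability $1-O(n^{-10})$ this changes no entry. For fixed unit vectors $a,a'$, the modified form $a^TMa'$ is a $C\sqrt{\log n/n}$-Lipschitz function of $U$. By concentration on $SO(n)$, its deviations of size $t$ have probability at most $2e^{-cn^2t^2/\log n}$. A net argument gives the bound.

Under (1), the same bound holds for our $U$. The variables $Z_i=((XX^T)_{ii}-N)/\sqrt N$ are i.i.d. Subtracting their empirical mean gives the vector
$$Z^\circ=N^{-1/2}M\lambda.$$
By (20), $Z^\circ$ is within $o_P(1)$, in Euclidean norm, of $N^{-1/2}M\bar\lambda$, which is a function of $U$ alone. Therefore the statistics
$$n^{-1}\sum_i(Z_i^\circ)^2\qquad\text{and}\qquad n^{-1/2}\sum_i(Z_i^\circ)^3$$
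have the same limit laws as for Gaussian entries.

The first tends to $E\xi^4-1$, so $E\xi^4=3$. The second then equals $n^{-1/2}\sum_i(Z_i^3-6Z_i)+o_P(1)$. It is asymptotically normal with mean $\sqrt c\,E(\xi^2-1)^3$. Hence $E(\xi^2-1)^3=8$, that is, $E\xi^6=15$. ∎

**Proposition D.** Let $\xi_0$ have the $m$-point Gauss–Hermite quadrature law, with $m\ge2$ and $2m-1\ge p$. Put $\xi=\sqrt{1-\delta^2}\,\xi_0+\delta Z$, with $Z$ an independent standard Gaussian. This law is symmetric and regular, and its first $p$ moments are Gaussian.

With probability tending to one, $XX^T$ lies within Hilbert–Schmidt distance $C\delta N^{3/2}$ of a fixed set $\mathcal A$ of at most $m^{nN}$ matrices. Here $C$ does not depend on $\delta$.

Now let $X$ be Gaussian, and condition on its first $\lfloor n/2\rfloor$ rows. With probability tending to one, their Gram matrix is at least $c'NI$. The off-diagonal block of $XX^T$ is then a Gaussian vector of dimension at least $n^2/5$, with covariance at least $c'NI$. So any ball of radius $3C\delta N^{3/2}$ has conditional probability at most $(C'\delta/c)^{n^2/5}$. For $\delta$ small in terms of $c$ and $m$, the union of these balls over $\mathcal A$ has probability tending to zero.

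By (20), the event
$$\operatorname{dist}\big(U\operatorname{diag}(\bar\lambda)U^T,\mathcal A\big)\le2C\delta N^{3/2}$$
therefore has probability tending to one for $\xi$, and to zero for Haar $U$. ∎
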